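\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\spec}{Spec}
\def\C{\mathbb C}\def\Q{\mathbb Q}\def\bP{\mathbb P}\def\bH{\mathbb H}
\def\cA{\mathcal A}\def\cC{\mathcal C}\def\cE{\mathcal E}\def\cF{\mathcal F}
\def\cG{\mathcal G}\def\cH{\mathcal H}\def\cI{\mathcal I}\def\cJ{\mathcal J}
\def\cK{\mathcal K}\def\cL{\mathcal L}\def\cM{\mathcal M}\def\cN{\mathcal N}
\def\cO{\mathcal O}\def\cP{\mathcal P}\def\cS{\mathcal S}\def\cT{\mathcal T}
\def\cZ{\mathcal Z}
\def\ep{\epsilon}\def\De{\Delta}\def\Om{\Omega}\def\om{\omega}\def\Th{\Theta}
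\def\sing{{\rm sing}}\def\ip{\mathbin{\lrcorner}}\def\bd{\mathbf d}

\begin{document}
\title{Deformations of Compact Calabi--Yau Pairs\\ with Arbitrary Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a compact normal K\"ahler space and $\De$ an effective $\Q$-divisor with $K_X+\De\sim_\Q0$. We prove that the obstruction to deforming $(X,\De)$ together with its volume form concentrates upon the singularities of the pair. These need not be isolated, log canonical or Cohen--Macaulay. When the canonical sheaf is trivial we prove the same for all deformations of $X$, assuming Serre's condition $S_3$ and a condition on $H^1(X,\cO_X)$. Examples in every dimension $n\ge3$ show that neither assumption can be omitted.
\end{abstract}

\section{Introduction}
The Bogomolov--Tian--Todorov theorem fails for singular Calabi--Yau varieties \cite{Gross2}. This paper is about the following substitute for it.

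\begin{dfn}\label{dfn: conc}
Let $X$ be a compact complex space, possibly with extra structure, and $\Sigma\subseteq X$ a closed subset. The obstruction to deforming $X$ {\it concentrates upon} $\Sigma$ if the following holds for every small extension $A'\to A$ of Artin local $\C$-algebras: a deformation over $A$ lifts to $A'$ as soon as its restriction to some neighbourhood of $\Sigma$ does. The global lift is not required to extend the local one.
\end{dfn}

Let $X$ have trivial canonical sheaf. Building on Namikawa \cite{Nam}, Gross \cite[Theorem 2.2]{Gross} proved a concentration theorem for threefolds with canonical singularities. Imagi \cite[Theorem 1.2]{Im} proved one for K\"ahler spaces of any dimension $n$ whose singularities are isolated, rational and quasi-homogeneous and whose links have $b_{n-2}=0$ or $b_{n-1}=0$. (His notion of concentration follows from ours; see Remark \ref{rmk: compare}.) Friedman \cite{Fr} extended this to isolated Gorenstein Du Bois singularities when $H^1(X,\cO_X)=0$. He also replaced the K\"ahler condition by the $\partial\bar\partial$-lemma on a resolution, a direction we do not pursue. The later smoothing theorems \cite{Ten,Im2} also concern isolated log canonical singularities. For non-isolated singularities there are unobstructedness theorems under higher Du Bois conditions \cite{FL,Ning}.

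One would like to remove every hypothesis on the singularities. We show that this is possible if the volume form is deformed along with $X$, and impossible otherwise. Moreover $K_X$ need not be trivial: it is enough that some multiple of $-K_X$ be effective.

\begin{dfn}\label{dfn: pair}
A {\it compact Calabi--Yau pair} consists of a connected compact normal K\"ahler space $X$ of dimension $n\ge2$ and an effective $\Q$-divisor $\De$ such that $m(K_X+\De)\sim0$ for some integer $m\ge1$. We fix $m$ and a generator $s$ of $\cO_X(m(K_X+\De))$, and write $D$ for the support of $\De$. We fix also an analytic subset $Z$ of codimension $\ge2$ outside which $X$ is smooth and $D$ has simple normal crossings, for instance $Z=X^\sing\cup D^\sing$.

Let $\cJ\subseteq\cO_X$ be the ideal of functions $h$ with ${\rm ord}_F\,h\ge-a(F)$ for every prime divisor $F$ over $X$, where $a(F)$ is the log discrepancy of $(X,\De)$; compare \cite{FST}. It defines a subspace $N\subset X$, whose points are those at which $(X,\De)$ is not log canonical.
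\end{dfn}

If the coefficients of $\De$ are at most $1$ then $N\subseteq Z$ as sets. By a deformation of $(X,\De)$ we mean one along which $m(K_X+\De)$ stays Cartier, and by a deformation of $(X,\De,s)$ one which is given in addition a lift of $s$; see Definition \ref{dfn: def}. We shall refer to the condition
\begin{equation}\label{star}
\text{the restriction map $H^1(X,\cO_X)\to H^1(N,\cO_N)$ is zero.}
\end{equation}
It holds if $H^1(X,\cO_X)=0$, and also if $(X,\De)$ is log canonical outside a finite set.

\begin{thm}\label{main1}
Let $(X,\De)$ be any compact Calabi--Yau pair.
\begin{itemize}
\item[\bf(i)] The obstruction to deforming $(X,\De,s)$ concentrates upon $Z\cup N$.
\item[\bf(ii)] If \eqref{star} holds then so does the obstruction to deforming $(X,\De)$.
\end{itemize}
\end{thm}

The next theorem is the direct generalization of \cite[Theorem 1.2]{Im}.

\begin{thm}\label{main2}
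Let $X$ be a compact normal K\"ahler space with trivial canonical sheaf which satisfies Serre's condition $S_3$ and \eqref{star}. Then the obstruction to deforming $X$ concentrates upon $X^\sing$.
\end{thm}

Both of its hypotheses are needed.

\begin{thm}\label{main3}
For every $n\ge3$ there are normal projective $n$-folds $X_1,X_2$ with trivial canonical sheaf whose obstructions do not concentrate upon their singular loci, such that $X_1$ has only hypersurface singularities and $X_2$ has only one singular point, which is quasi-homogeneous. In particular $X_1$ satisfies $S_3$ and $X_2$ satisfies \eqref{star}.
\end{thm}

We shall in fact prove a finer form of Theorem \ref{main1}, namely Theorem \ref{thm: fine}, in which a lift on a whole neighbourhood is needed only along $N$. Elsewhere it suffices to have local lifts which are locally isomorphic to each other. Here are two consequences.

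\begin{cor}\label{cor: unob}
Let $X$ be a compact normal K\"ahler space of dimension $\ge2$ with local complete intersection singularities.
\begin{itemize}
\item[\bf(i)] Let $D\in|-mK_X|$ with $m\ge1$, and let the singularities of $X$ and of $D$ be isolated. Then the deformations of $(X,D)$ are unobstructed.
\item[\bf(ii)] Let $X$ be log canonical with $K_X$ torsion, and let $H^1(X,\cT^1_X)=0$, where $\cT^1_X=\mathcal Ext^1(\Om^1_X,\cO_X)$. Then the deformations of $X$ are unobstructed.
\end{itemize}
\end{cor}

For $X$ and $D$ smooth, (i) goes back to \cite{KKP,Iac,Sano}; see \cite[\S6]{Cao} for R.~Zhang's results on log smooth K\"ahler pairs. Friedman \cite{Fr} allows $X$ isolated Du Bois singularities away from a normal crossing anticanonical divisor. In (i) the singularities need not be Du Bois and $D$ may pass through $X^\sing$. The statement is false if the singularities of $D$ are not isolated \cite{FPR}.

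The proof follows a familiar pattern: an obstruction has zero period, and by Hodge theory a class with zero period vanishes. For manifolds this is the Kodaira principle \cite{Cle,Man,IM}, and deforming a form together with its period is the method of \cite{KV,Zou}. The comparison of obstructions with the topology of the regular locus is due in this context to \cite{Nam,Gross,Im,Fr}. Our use of the first two steps of the Hodge filtration of a Hodge module is suggested by \cite{KeS,MP}.

The new point is the place in which we take periods. Suppose for simplicity that $\De=0$ and $m=1$, and let $j$ be the inclusion of the regular locus. We use the perverse sheaf $\cP={}^p\cH^0(Rj_*\C[n])$, which has two useful properties. First, a morphism from a coherent sheaf to $\cP[1]$ vanishes if it does so on the regular locus, so periods can be computed without looking at the singularities. Secondly, the relevant step of its Hodge filtration is a complex with only two terms, and this forces the deformations of the regular locus which it describes to extend to $X$.

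In \S\ref{sect: def} we describe obstructions by cocycles. In \S\ref{sect: perv} we prove the first property of $\cP$, and in \S\ref{sect: per} we deduce that obstructions have zero period. The second property is treated in \S\ref{sect: Hodge}, the only place where the K\"ahler condition is used. Theorems \ref{main1} and \ref{main2} are proved in \S\ref{sect: proof}, and Theorem \ref{main3} in \S\ref{sect: ex}, which can be read independently. In \S\ref{sect: rmk} we comment on the hypotheses.

\section{Deformation Functors}\label{sect: def}
Throughout \S\S\ref{sect: def}--\ref{sect: proof} we keep the notation of Definition \ref{dfn: pair}. Put $U:=X\setminus Z$ and $W:=U\setminus D$, with inclusions $\iota:U\to X$ and $j:W\to X$. We use the classical topology, and derived categories are those of sheaves of $\C$-vector spaces. The kernel of a small extension $A'\to A$ is written $\C\ep$.

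The $m^{\rm th}$ roots of $s$ form an unramified $\mu_m$-cover $q:\widetilde W\to W$ with a tautological $n$-form $\Om$. Let $L\subseteq q_*\C$ be the rank-one local system for which $K_W\otimes_\C L=\cO_W\Om$. Put $\om:=\cO_X\Om\subseteq j_*(K_W\otimes L)$.

Let $\Th$ be the coherent sheaf of derivations of $\cO_X$ which preserve the ideal of $D$. As $X$ is normal, $\Th=\iota_*T_U(-\log D)$. For $v\in\Th$ the Lie derivative $\cL_v\Om$ lies in $\om$ over $U$, and hence everywhere. So there is a complex
\[
\cG:=[\Th\xrightarrow{\ \partial\ }\om],\qquad \partial v:=-\cL_v\Om,
\]
which we place in degrees $-1$ and $0$.

\begin{dfn}\label{dfn: def}
Let $V\subseteq X$ be open and $A$ an Artin local $\C$-algebra. Consider a flat deformation $V_A$ of $V$ together with a divisor $D_A$ over $V\cap U$ such that $(V_A|_{V\cap U},D_A)$ is a locally trivial deformation of $(V\cap U,D)$. Define $\De_A$ by giving the components of $D_A$ the coefficients they have in $\De$. A {\it volume form} is a generator $s_A$ of $K_{V_A/A}^{m}(m\De_A)$ over $V\cap U$ which reduces to $s$. We identify it with its unique $m^{\rm th}$ root $\Om_A$ reducing to $\Om$, which is an $L$-valued relative $n$-form on $V\cap W$.

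We call $(V_A,D_A)$ a {\it deformation of $(V,\De)$} if it has a volume form on some neighbourhood of each point of $V$, including the points of $Z$. We call $(V_A,D_A,\Om_A)$ a {\it deformation of $(V,\De,s)$}.
\end{dfn}

By normality, flatness and induction on the length of $A$ we have
\begin{equation}\label{Hartogs}
\cO_{V_A}=\iota_*(\cO_{V_A}|_{V\cap U}).
\end{equation}
So isomorphisms of deformations extend uniquely across $Z$, and two volume forms differ by a unit of $\cO_{V_A}$. In particular, given a deformation of $(V,\De)$ over $A'$, every volume form on its reduction to $A$ lifts locally. The automorphisms of such a deformation which are the identity modulo $\ep$ are the maps $1+\ep v$ with $v\in\Th$.

\begin{lem}\label{lem: S3}
Let $\De=0$ and $m=1$, and let $X$ satisfy $S_3$. Then every flat deformation of an open subset of $X$ has volume forms locally.
\end{lem}
\begin{proof}
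The locus $Z'$ at which $X$ is not Cohen--Macaulay has codimension $\ge3$. Outside it $X$ is Gorenstein, so the relative dualizing sheaf of the deformation is invertible there. Near a point of $Z'$ we lift $s$ on the complement of $Z'$ through successive small extensions. The obstructions lie in the stalk of the local cohomology sheaf $\cH^2_{Z'}(\cO_X)$. This vanishes by $S_3$ and the theorem of Scheja and Trautmann \cite[Chapter II, \S3]{BS}.
\end{proof}

On the \v Cech $p$-cochains of a complex with differential $\partial$ we use the total differential $\bd:=\delta+(-1)^p\partial$.

\begin{dfn}\label{dfn: datum}
Let $A'\to A$ be a small extension and $\xi=(X_A,D_A,\Om_A)$ a deformation of $(X,\De,s)$. A {\it gluing datum} for $\xi$ consists of a finite Stein open cover $(V_i)$ of $X$, lifts $\xi_i=(X_i',D_i',\Om_i')$ of $\xi|_{V_i}$ to $A'$, and isomorphisms $g_{ij}:\cO_{X_j'}\to\cO_{X_i'}$ over $V_{ij}:=V_i\cap V_j$ which are the identity modulo $\ep$ and respect the divisors. Define cochains $\theta\in C^2(\Th)$ and $f\in C^1(\om)$ by
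\begin{equation}\label{thf}
g_{ij}g_{jk}=g_{ik}+\ep\theta_{ijk},\qquad g_{ij}\Om_j'=\Om_i'+\ep f_{ij}.
\end{equation}
Associativity gives $\delta\theta=0$. Applying the first equation to $\Om_k'$ gives $\delta f=\cL_\theta\Om$. So $\bd(\theta,f)=0$ and we get a class $[\theta,f]\in\bH^1(X,\cG)$.
\end{dfn}

This class is not yet the obstruction, because we are free to change the local lifts. We enlarge $\cG$ to allow for that.

A first-order deformation of $(U,\De,s)$ is locally the trivial deformation of the pair with a volume form $\Om+\ep u$, $u\in\om$. For $v\in\Th$ the map $1+\ep v$ is an isomorphism from the deformation $u$ to the deformation $u-\partial v$. Thus these deformations form the Picard stack associated with $\cG|_U$. Choose an injective resolution $\cG|_U\subseteq\cI^\bullet$ in degrees $\ge-1$. By \cite[\S1.4]{SGA} the description extends additively to $\cI^\bullet$: a cocycle $\nu\in\cI^0$ defines a first-order deformation, and a section $v\in\cI^{-1}$ defines an isomorphism $\tau_v:\nu\to\nu-\partial v$.

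\begin{dfn}\label{dfn: Ghat}
For $V\subseteq X$ open, let $\cZ(V)$ be the space of cocycles in $\cI^0(V\cap U)$ whose underlying deformation of the manifold $V\cap U$ extends to a flat deformation of $V$. By \eqref{Hartogs} this is a local condition on $V$, so $\cZ$ is a sheaf. Put $\widehat\cG:=[\iota_*\cI^{-1}\to\cZ]$. Then $\cG\subseteq\widehat\cG\subseteq\iota_*\cI^\bullet=R\iota_*(\cG|_U)$.
\end{dfn}

\begin{lem}\label{lem: glue}
If $[\theta,f]$ maps to zero in $\bH^1(X,\widehat\cG)$ then $\xi$ lifts to $A'$.
\end{lem}
\begin{proof}
After refining the cover we have $\theta=\delta v$ and $f=\delta\nu-\partial v$ with $v\in C^1(\iota_*\cI^{-1})$ and $\nu\in C^0(\cZ)$. Each $\nu_i$ is a first-order deformation of $(V_i,\De,s)$. First-order deformations act on lifts by the Baer sum, that is, by forming the fibre product over $\cO_X$ and changing the base by the addition map $A'\times_\C\C[\ep]\to A'$. This action is functorial and is additive on automorphisms.

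By \eqref{thf}, $g_{ij}$ is an isomorphism $\xi_j\to\xi_i+f_{ij}$ which respects the volume forms. Adding $\tau_{-v_{ij}}:-\nu_j\to-\nu_j+\partial v_{ij}$ to it we get an isomorphism
\[
\xi_j-\nu_j\longrightarrow\xi_i+f_{ij}-\nu_j+\partial v_{ij}=\xi_i-\nu_i .
\]
The failure of these isomorphisms to satisfy the cocycle condition is $\theta-\delta v=0$. So the lifts $\xi_i-\nu_i$ glue.
\end{proof}

The following test for belonging to $\cZ$ is essentially Schlessinger's \cite{Sch}.

\begin{lem}\label{lem: ext}
Embed a neighbourhood of $x\in X$ in a manifold $P$. An element of $(R^1\iota_*T_U)_x$ which maps to zero in $R^1\iota_*(T_P|_U)_x$ is induced by a first-order deformation of the germ $(X,x)$.
\end{lem}
\begin{proof}
The element comes from a germ of $\iota_*N_{U/P}$, where $N_{U/P}$ is the normal bundle. Let $I\subset\cO_P$ be the ideal of $X$. Since $\cO_X=\iota_*\cO_U$ we have $\iota_*N_{U/P}=\mathcal Hom_{\cO_P}(I,\cO_X)$, and this is the sheaf of first-order deformations of $X$ in $P$.
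\end{proof}

\section{Coherent and Perverse Sheaves}\label{sect: perv}
Here coherent sheaves are regarded merely as sheaves of vector spaces.

\begin{lem}\label{lem: van}
Let $\cF$ be a coherent sheaf on $X$ and $\cS$ a constructible sheaf whose support has complex dimension $\le d$. Then $H^p(X,\cF\otimes_\C\cS)=0$ for $p>d$.
\end{lem}
\begin{proof}
Using a stratification we reduce to showing that $H^p_c(S,i^{-1}\cF\otimes\mathbb V)=0$ for $p>\dim S$, where $i:S\to X$ is a locally closed complex submanifold and $\mathbb V$ a local system on it. Call a sheaf on $S$ {\it small} if its compactly supported cohomology vanishes in degrees $>\dim S$ on every open subset of $S$. The cokernel of an injection of small sheaves is small. Being small is a local property, by passage to direct limits and the Mayer--Vietoris sequence
\[
H^p_c(S_1)\oplus H^p_c(S_2)\to H^p_c(S_1\cup S_2)\to H^{p+1}_c(S_1\cap S_2).
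\]
Locally $\mathbb V$ is trivial, $X$ is embedded in an open subset of $\C^r$ in which $S$ is a coordinate subspace, and $\cF$ has a finite free resolution over $\cO_{\C^r}$. So it suffices to treat $i^{-1}\cO_{\C^r}$. Consider the Dolbeault complex in the variables along $S$, with smooth coefficients which are holomorphic in the other variables. By the Dolbeault lemma with holomorphic parameters, its restriction to $S$ is a resolution of $i^{-1}\cO_{\C^r}$ of length $\dim S$. Its terms are $C^\infty_S$ modules and hence soft.
\end{proof}

Put $\cP:={}^p\cH^0(Rj_*L[n])$. As $Rj_*L[n]$ lies in ${}^pD^{\ge0}$, there is a triangle
\begin{equation}\label{tri}
\cP\to Rj_*L[n]\to R\xrightarrow{+1},\qquad R\in{}^pD^{\ge1}.
\end{equation}

\begin{prop}\label{prop: unique}
Let $\cE$ be a bounded complex of sheaves of vector spaces on $X$ in degrees $\le0$, each of whose terms is a finite successive extension of coherent sheaves. Then the restriction map
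\[
\Hom(\cE,\cP[k])\to\Hom(\cE|_W,L[n+k])
\]
is bijective for $k=0$ and injective for $k=1$.
\end{prop}
\begin{proof}
By \eqref{tri} and adjunction it suffices to show that $\Hom(\cF,R[k])=0$ for $\cF$ coherent and $k\le0$. Let $R^\vee$ be the Verdier dual of the constructible complex $R$. By Verdier duality $\Hom(\cF,R[k])$ is the dual of $\bH^{-k}(X,\cF\otimes_\C R^\vee)$. Since $R^\vee\in{}^pD^{\le-1}$, the support of $\cH^l(R^\vee)$ has dimension $\le-l-1$. By Lemma \ref{lem: van} we have $H^p(X,\cF\otimes\cH^l(R^\vee))=0$ whenever $p+l\ge0$, and the claim follows.
\end{proof}

\section{Periods of Obstructions}\label{sect: per}
\begin{dfn}\label{dfn: period}
Let $\cA$ be the resolution of $L[n]$ whose degree-$k$ term is the sheaf of smooth $L$-valued $(n+k)$-forms on $W$, with differential $-d$. There is a chain map $\cG|_W\to\cA$ which sends $v\in\Th$ to $v\ip\Om$ and is the inclusion on $\om$. By Proposition \ref{prop: unique} it extends uniquely to a morphism $\Pi:\cG\to\cP$, which we call the {\it period morphism}.
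\end{dfn}

\begin{thm}\label{thm: period}
For every gluing datum we have $\Pi[\theta,f]=0$ in $\bH^1(X,\cP)$.
\end{thm}
\begin{proof}
A cohomology class of $\cP$ need not be determined by its restriction to $W$. We therefore write $[\theta,f]$ as a value of a morphism to which Proposition \ref{prop: unique} applies.

Put $\om_A:=\cO_{X_A}\Om_A$ and $\om_i':=\cO_{X_i'}\Om_i'$. The sheaf $\om_A$ is a successive extension of copies of $\cO_X$. On $V_i$ there is an exact sequence $0\to\ep\om\to\om_i'\to\om_A\to0$, and $g_{ij}$ maps $\om_j'$ onto $\om_i'$. Denote by $\cC^\bullet$ the sheaf-theoretic \v Cech resolution for the cover $(V_i)$. For $B\subseteq X$ open, let $\cE(B)$ consist of the pairs $(u,(u_i))$ in which $u\in\om_A(B)$ and each $u_i\in\om_i'(B\cap V_i)$ lifts $u$. As $B\cap V_i$ is Stein when $B$ is, there is an exact sequence
\[
0\to\cC^0(\om)\xrightarrow{\ \ep\ }\cE\to\om_A\to0.
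\]
For $(u,(u_i))\in\cE$ let $\bar u=a\Om\in\om$ be the reduction of $u$, and define $\phi\in\cC^1(\om)$ by $g_{ij}u_j=u_i+\ep\phi_{ij}$. Put
\[
c(u,(u_i)):=(a\theta,\phi)\in\cC^2(\Th)\oplus\cC^1(\om).
\]
As in Definition \ref{dfn: datum} we have $\delta\phi=\cL_\theta\bar u=\cL_{a\theta}\Om$, so $\bd\circ c=0$. For $e\in\cC^0(\om)$ we have $c(0,\ep e)=\bd(0,e)$. Thus $e\mapsto(0,e)$ and $c$ form a chain map from $[\cC^0(\om)\to\cE]$, placed in degrees $0$ and $1$, to the total complex of $\cC^\bullet(\cG)$. It defines a morphism
\[
o:\om_A[-1]\to\cG.
\]
Since $c(\Om_A,(\Om_i'))=(\theta,f)$, this morphism sends $\Om_A\in H^0(X,\om_A)$ to $[\theta,f]$. We claim that $\Pi\circ o=0$. By Proposition \ref{prop: unique} it is enough to show this on $W$, where we work from now on.

There is an $A$-algebra homomorphism $h:\cO_{X_A}\to C^\infty_W\otimes A$ which reduces to the inclusion $\cO_W\subset C^\infty_W$, and there are lifts $h_i:\cO_{X_i'}\to C^\infty_W\otimes A'$ of $h$ over $V_i\cap W$. Indeed, such homomorphisms lift locally through small extensions: one lifts the images of the coordinates and substitutes them into Taylor series. Two lifts differ by a smooth $(1,0)$ vector field, so lifts exist globally by partitions of unity. The maps $h_i$ extend to relative differential forms and commute with $d$.

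On $V_{ij}\cap W$ we have $h_ig_{ij}=h_j+\ep\eta_{ij}$ for a smooth $(1,0)$ vector field $\eta_{ij}$. On forms this reads $h_ig_{ij}=h_j+\ep\cL_{\eta_{ij}}$. Computing $h_ig_{ij}g_{jk}$ in two ways gives
\begin{equation}\label{eta}
\theta=\delta\eta.
\end{equation}
Choose a linear map $\lambda:A'\to\C$ with $\lambda(\ep)=1$. For $(u,(u_i))\in\cE$ put $b_i:=\lambda(h_iu_i)$. This is a closed $n$-form, because $u_i$ is a relative form of top degree. Applying $\lambda h_i$ to the equation $g_{ij}u_j=u_i+\ep\phi_{ij}$ gives
\begin{equation}\label{phi}
\phi_{ij}=b_j-b_i+d(\eta_{ij}\ip\bar u).
\end{equation}
Define a sheaf homomorphism
\[
H:\cE|_W\to\cC^1(\cA^{-1})\oplus\cC^0(\cA^0),\qquad H(u,(u_i)):=(\eta\ip\bar u,\,b).
\]
By \eqref{eta} and \eqref{phi} we have $\bd H(u,(u_i))=(\theta\ip\bar u,\phi)$, which is the image of $c(u,(u_i))$ in $\cC^\bullet(\cA)$. Also $H(0,\ep e)=(0,e)$. So $H$ is a null-homotopy of the chain map which represents $(\Pi\circ o)|_W$.
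\end{proof}

\section{Hodge Modules}\label{sect: Hodge}
We use the following parts of Saito's theory on complex spaces.
\begin{itemize}
\item[\bf(a)] For each closed embedding of an open subset of $X$ in a manifold $P$, a mixed Hodge module on $X$ gives a holonomic right $\mathcal D_P$ module $\cM$ with a filtration by coherent sheaves $F_k\cM$. Its de Rham complex lies in degrees $\le0$ and is filtered by
\[
F_k\DR\cM=[\cdots\to F_{k-2}\cM\otimes\Lambda^2T_P\to F_{k-1}\cM\otimes T_P\to F_k\cM].
\]
These are the local models of a filtered complex $\DR\cM$ on $X$, which represents the underlying complex perverse sheaf. Its formation is compatible with proper direct images \cite[\S2]{Sa1}, \cite[\S2]{Sa2}.
\item[\bf(b)] The direct image of a graded-polarizable mixed Hodge module under a projective morphism is strict. Its cohomology modules are again such modules, and they are computed by a weight spectral sequence of polarizable Hodge modules \cite[2.14, 2.15]{Sa2}. Polarizable pure Hodge modules are semisimple. The projective direct image of a polarizable pure module is the sum of its shifted cohomology modules, compatibly with $F$ and with the rational structure \cite[\S5]{Sa1}, \cite{Del}.
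\item[\bf(c)] Take a local system with finite monodromy on the complement of a simple normal crossing divisor in a manifold. The filtered de Rham complex of its direct image is, up to shift, the logarithmic de Rham complex of its Deligne extension with residues in $[0,1)$, filtered by the degree of forms \cite[3.11]{Sa2}.
\end{itemize}

\begin{prop}\label{prop: Hodge}
Put $\om_H:=\cJ\Om$. There are a coherent subsheaf $\Th_H\subseteq\Th$ such that $\cG_H:=[\Th_H\to\om_H]$ is a subcomplex of $\cG$, and a factorization $\cG_H\to\cK\to\cP$ of $\Pi|_{\cG_H}$, with the following properties.
\begin{itemize}
\item[\bf(i)] $\cG_H=\cG$ on $X\setminus N$, and $\cG_H\to\cK$ is an isomorphism on $U$.
\item[\bf(ii)] On an open set embedded in a manifold $P$, the morphism $\cG_H\to\cK$ is represented by an inclusion into a complex $[\cK^{-1}\to\cK^0]$ with $\Th_H\subseteq\cK^{-1}\subseteq T_P|_X$.
\item[\bf(iii)] The maps $H^k(X,\om_H)\to\bH^k(X,\cP)$ and $\bH^k(X,\cK)\to\bH^k(X,\cP)$ are injective for every $k$.
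\end{itemize}
\end{prop}
\begin{proof}
Extend $q:\widetilde W\to W$ to a normal finite cover of $X$ and resolve it equivariantly. We get a projective morphism $\rho:Y\to X$ from a compact manifold with a $\mu_m$-action, such that $\rho^{-1}(W)=\widetilde W$ and $B:=Y\setminus\widetilde W$ is a simple normal crossing divisor. Since $X$ is K\"ahler, so is $Y$. Let $\tilde\jmath:\widetilde W\to Y$ be the inclusion and put
\[
\cN:=\cH^0\rho_*\bigl(\tilde\jmath_*\Q^H_{\widetilde W}[n]\bigr).
\]
The underlying perverse sheaf is ${}^p\cH^0(Rj_*q_*\Q[n])$. Let $\cM$ be the $\mu_m$-eigenspace of the underlying filtered $\mathcal D$-module which corresponds to $L$. Then $\DR\cM\cong\cP$. By adjunction $\cP$ has no non-zero subobject supported on $X\setminus W$, so $\cM$ has no non-zero local section supported there.

Index the filtration of $K_Y(*B)$ so that its first non-zero step is $F_0=K_Y(B)$. By strictness $F_{-1}\cM=0$, and $F_0\cM$ is the eigensheaf of $\rho_*K_Y(B)$ corresponding to $L$. Its sections are the forms $h\Om$ with at most logarithmic poles on $Y$; that is, $h$ is meromorphic and ${\rm ord}_F\,h\ge-a(F)$ for all $F$. A component $F$ of $D$ has $a(F)<1$, so $h$ has no pole along it. By normality $h$ is holomorphic. Thus $F_0\cM=\cJ\Om=\om_H$.

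Put $\cK:=F_1\DR\cM$. In a local embedding this is the complex $[\om_H\otimes T_P\to F_1\cM]$, and we regard its first term as a subsheaf of $T_P|_X$ by $h\Om\otimes v\mapsto hv$. It contains $F_0\DR\cM=\om_H$. Put $\Th_H:=\cH^{-1}(\gr^F_1\DR\cM)$ and let $\cG_H$ be the inverse image in $\cK$ of $\tau_{\le-1}\gr^F_1\DR\cM$. Then $\cG_H$ is the two-term complex $[\Th_H\to\om_H]$, and locally
\begin{equation}\label{ThH}
\Th_H=\ker\bigl(\om_H\otimes T_P\to F_1\cM/F_0\cM\bigr).
\end{equation}
In particular $\Th_H$ is coherent and torsion-free.

By (c), the complex $\cK|_U$ is filtered quasi-isomorphic to the last two terms of the logarithmic de Rham complex, which are $[\cJ T_U(-\log D)\xrightarrow{\partial}\cJ\Om]$. Hence $\cG_H\to\cK$ is an isomorphism on $U$. Restriction to $U$ then identifies $\cG_H$ with a subcomplex of $\cG=\iota_*(\cG|_U)$, and (ii) holds. We normalize the isomorphism $\DR\cM\cong\cP$ so that the composite $\cG_H\to\cK\to\cP$ agrees with $\Pi$ on $W$. By Proposition \ref{prop: unique} they agree on $X$.

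Outside $N$ we have $\om_H=\om$. If $v$ is a local section of $\Th$ there, the image of $\Om\otimes v$ in $F_1\cM$ agrees on $W$ with $-\cL_v\Om\in F_0\cM$. The two are therefore equal, and $v\in\Th_H$ by \eqref{ThH}. This proves (i).

Property (iii) follows once we know that the filtered complex $R\Gamma(X,\DR\cN)$ is strict. For $X$ projective this is (b). In general let $B^{(l)}$ be the disjoint union of the $l$-fold intersections of components of $B$, with $B^{(0)}=Y$. The graded piece of weight $n+l$ of $\tilde\jmath_*\Q^H_{\widetilde W}[n]$ is $Q_l:=\Q^H_{B^{(l)}}[n-l](-l)$. By (b), the graded piece $\cN_l$ of weight $n+l$ of $\cN$ is a subquotient of $\cH^0\rho_*Q_l$, hence a direct summand of it, and hence a direct summand of $\rho_*Q_l$. As $B^{(l)}$ is compact K\"ahler, $R\Gamma(X,\DR\cN_l)$ is strict and its $k^{\rm th}$ cohomology is a Hodge structure of weight $n+l+k$. So $R\Gamma(X,\DR\cN)$ is a mixed Hodge complex, and it is therefore strict \cite[2.15]{Sa2}.
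\end{proof}

\begin{cor}\label{cor: Hodge}
If $\alpha\in\bH^1(X,\cG_H)$ and $\Pi\alpha=0$ then $\alpha$ maps to zero in $\bH^1(X,\widehat\cG)$.
\end{cor}
\begin{proof}
By Proposition \ref{prop: Hodge}(iii), $\alpha$ maps to zero in $\bH^1(X,\cK)$. So it suffices to factor the inclusion $\cG_H\to\widehat\cG$ through $\cK$. The morphism $\cK|_U\cong\cG_H|_U\to\cG|_U$ is adjoint to a morphism $\kappa:\cK\to\iota_*\cI^\bullet$. In a local embedding consider the composite
\[
\cK\xrightarrow{\ \kappa\ }R\iota_*(\cG|_U)\to R\iota_*T_U[1]\to R\iota_*(T_P|_U)[1].
\]
By Proposition \ref{prop: Hodge}(ii) there is a chain map $\cK\to\cK^{-1}[1]\to T_P|_X[1]$, and on $U$ it agrees with this composite. By adjunction the composite factors through $T_P|_X[1]$, and so it is zero on $\cH^0$. Lemma \ref{lem: ext} shows now that $\kappa$ maps $\cH^0(\cK)$ into $\cH^0(\widehat\cG)$.

The quotient $Q:=\iota_*\cI^\bullet/\widehat\cG$ lies in degrees $\ge0$, and $\cK$ has cohomology in degrees $\le0$. Hence $\Hom(\cK,Q)=\Hom(\cH^0\cK,\cH^0Q)$, and $\kappa$ induces zero in this group. So $\kappa$ lifts to $\cK\to\widehat\cG$. Its composite with $\cG_H\to\cK$ is the inclusion, because the two agree as morphisms to $\iota_*\cI^\bullet$ and $\Hom(\cG_H,Q[-1])=0$.
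\end{proof}

\section{Proof of Theorems \ref{main1} and \ref{main2}}\label{sect: proof}
Condition \eqref{star} enters only through the next lemma.

\begin{lem}\label{lem: star}
Suppose that \eqref{star} holds.
\begin{itemize}
\item[\bf(i)] If a gluing datum has $\theta\in C^2(\Th_H)$ then the lifts $\Om_i'$ of $\Om_A$ can be changed so that $f\in C^1(\om_H)$.
\item[\bf(ii)] Every deformation of $(X,\De)$ has a global volume form.
\end{itemize}
\end{lem}
\begin{proof}
(i) The cocycle $\partial\theta\in C^2(\om_H)$ equals $\bd(\theta,0)$. So its class maps to zero in $\bH^2(X,\cG_H)$, and hence in $\bH^2(X,\cP)$. By Proposition \ref{prop: Hodge}(iii) it vanishes in $H^2(X,\om_H)$. As the cover is Stein, there is $f^0\in C^1(\om_H)$ with $\delta f^0=-\partial\theta=\delta f$. Condition \eqref{star} says that $H^1(X,\om_H)\to H^1(X,\om)$ is surjective. So $f-f^0=f^1+\delta e$ with $f^1\in C^1(\om_H)$ and $e\in C^0(\om)$. Replacing $\Om_i'$ by $\Om_i'-\ep e_i$ turns $f$ into $f^0+f^1$.

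(ii) We use induction on the length of the base. Take a deformation over $A'$ whose reduction to $A$ has a volume form. Restrict it to a fine enough Stein cover, lift the volume form on each member and put $g_{ij}=1$. This is a gluing datum with $\theta=0$. By (i) we may suppose that $f$ is a cocycle of $\om_H$. By Theorem \ref{thm: period} and Proposition \ref{prop: Hodge}(iii) it is a coboundary $\delta e$. The forms $\Om_i'-\ep e_i$ then glue.
\end{proof}

\begin{thm}\label{thm: fine}
Let $A'\to A$ be a small extension. Let $\xi$ be either a deformation of $(X,\De,s)$ over $A$, or a deformation of $(X,\De)$ over $A$; in the second case suppose that \eqref{star} holds. Suppose that $\xi$ has lifts to $A'$ on the members of an open cover of $X$, that one member contains $N$, and that on the overlaps these lifts are locally isomorphic as lifts of the deformation of the pair. Then $\xi$ lifts to $A'$.
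\end{thm}
\begin{proof}
In the second case give $\xi$ a volume form by Lemma \ref{lem: star}(ii). Let $V$ be the member which contains $N$. Choose a finite Stein refinement $(V_i)$ such that every $V_i$ meeting $N$ lies in $V$. Give these $V_i$ the restriction of the lift over $V$, and give each other $V_i$ the restriction of any of the given lifts. In the second case take the $V_i$ so small that the volume form lifts on each of them.

Put $g_{ij}:=1$ if $V_i$ and $V_j$ both meet $N$. For the other pairs the local isomorphisms form a torsor under the coherent sheaf $\Th$ on the Stein space $V_{ij}$, so we can choose $g_{ij}$. We have now a gluing datum.

If $V_{ijk}$ meets $N$ then $\theta_{ijk}=0$, and otherwise $\Th_H=\Th$ on $V_{ijk}$. So $\theta\in C^2(\Th_H)$. In the first case the same argument gives $f\in C^1(\om_H)$. In the second case we arrange this by Lemma \ref{lem: star}(i). Thus $(\theta,f)$ defines a class in $\bH^1(X,\cG_H)$, whose period is zero by Theorem \ref{thm: period}. Corollary \ref{cor: Hodge} and Lemma \ref{lem: glue} give the lift.
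\end{proof}

\begin{proof}[Proof of Theorems \ref{main1} and \ref{main2}]
Near a point of $U$ lifts exist, and any two are locally isomorphic as lifts of the deformation of the pair. So a lift on a neighbourhood of $Z\cup N$ can be completed to a family of lifts as in Theorem \ref{thm: fine}. This proves Theorem \ref{main1}.

For Theorem \ref{main2} we may suppose that $X$ is connected of dimension $\ge2$. Take $\De=0$, $m=1$ and $Z=X^\sing$, which contains $N$. By Lemma \ref{lem: S3} the deformations of $(V,\De)$ are then all the flat deformations of $V$, for every open $V\subseteq X$. So Theorem \ref{main1}(ii) applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: unob}]
In both cases the relative dualizing sheaf of every deformation is invertible.

(i) Take $\De=D/m$ and $Z=X^\sing\cup D^\sing$. Then $N\subseteq Z$ is finite and \eqref{star} holds. A deformation of $(X,D)$, that is, a flat deformation with a relative Cartier divisor, is a deformation of $(X,\De)$. Conversely, for a deformation of $(X,\De)$ the sheaf $\cO(D_A)$ is trivial on a punctured neighbourhood of each point of $Z$. By \eqref{Hartogs} the equation of $D_A$ extends to a function lifting an equation of $D$, so $D_A$ extends uniquely to a relative Cartier divisor. The two deformation problems therefore coincide. Near $Z$ lifts exist, as we can lift the equations of the complete intersection $X$ and that of $D$. Now apply Theorem \ref{main1}(ii).

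(ii) Take $\De=0$, so that $N$ is empty. Local lifts exist, and their local isomorphism classes form a torsor under $\cT^1_X$. As $H^1(X,\cT^1_X)=0$ this torsor has a global section, and Theorem \ref{thm: fine} applies.
\end{proof}

\section{Proof of Theorem \ref{main3}}\label{sect: ex}
Both examples compactify the total space of a canonical bundle. The obstruction arises from two vertical vector fields which do not commute, as in Kodaira and Spencer's example of a torus times $\bP^1$ \cite{KoS}. What has to be arranged is that it is invisible near the singularities.

Let $Y$ be a projective manifold of dimension $n-1$ and $p:M\to Y$ the total space of $K_Y$. Identify $Y$ with the zero-section and put $M^\times:=M\setminus Y$. In local coordinates $y$ on $Y$, with fibre coordinate $w$, the form $\Om=dw\wedge dy_1\wedge\dots\wedge dy_{n-1}$ is well defined and trivializes $K_M$. Put $e:=w\partial_w$. A local section $\beta$ of $K_Y$ defines a fibrewise constant vertical vector field $v_\beta$, and we have
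\[
v_\beta\ip\Om=p^*\beta,\qquad[e,v_\beta]=-v_\beta .
\]
For $\gamma\in H^1(Y,\cO_Y)$ let $P_t$ be the line bundle $\exp(t\gamma)$, and $M_t^\times$ the complement of the zero-section in $K_Y\otimes P_t$.

\begin{lem}\label{lem: ex}
Let $X$ be a normal projective variety containing $M$ as an open subset whose complement has codimension $\ge2$, and put $V:=X\setminus Y$. Suppose that $\gamma\in H^1(Y,\cO_Y)$ and $\zeta\in H^0(Y,\Om^{n-2}_Y)$ satisfy the following conditions:
\begin{itemize}
\item[\bf(i)] $\gamma\wedge c_1(K_Y)\wedge\zeta\ne0$ in $H^2(Y,K_Y)$;
\item[\bf(ii)] over $\C[t]/(t^3)$ the deformation $M_t^\times$ of $M^\times$ extends to a deformation of $V$.
\end{itemize}
Then $X$ has trivial canonical sheaf and the obstruction to deforming it does not concentrate upon $X^\sing$.
\end{lem}
\begin{proof}
The form $\Om$ trivializes the canonical sheaf of $X$. Put $\beta:=c_1(K_Y)\wedge\zeta\in H^1(Y,K_Y)$. Choose Dolbeault representatives of $\gamma$ and $\beta$, and consider the $\bar\partial$-closed $T_M$-valued $(0,1)$ form $\varphi:=\gamma e+v_\beta$.

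As $p^*K_Y$ is trivial on $M^\times$, the class $p^*c_1(K_Y)$ vanishes in $H^1(M^\times,\Om^1)$. So $p^*\beta$ vanishes in $H^1(M^\times,\Om^{n-1})$; that is, $v_\beta$ vanishes in $H^1(M^\times,T_M)$. On $M^\times$ the class of $\varphi$ is therefore that of $\gamma e$. Up to the sign of $t$ this is the Kodaira--Spencer class of $M_t^\times$. Since $X=M\cup V$ and $M\cap V=M^\times$, we can glue the first-order deformation of $M$ defined by $\varphi$ to the first-order deformation of $V$ given by (ii). The result is a first-order deformation of $X$ which lifts to $\C[t]/(t^3)$ on the neighbourhood $V$ of $X^\sing$.

It does not lift on $M$. Indeed, the obstruction there is the class of $\frac12[\varphi,\varphi]=\pm v_{\gamma\wedge\beta}$ in $H^2(M,T_M)$. Restricting to $Y$ and projecting to the normal bundle $K_Y$ sends this to $\pm\gamma\wedge\beta$, which is non-zero by (i).
\end{proof}

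\paragraph{The variety $X_1$.}
Let $C$ be a smooth plane quartic, $F\subset\bP^3$ the cone over it, and $T$ an abelian variety of dimension $n-2$. Put $X_1:=F\times T$, which is normal and has hypersurface singularities. The complement of the vertex in $F$ is the total space of $\cO_C(1)=K_C$. So we are in the situation of Lemma \ref{lem: ex} with $Y=C\times T$.

Take non-zero elements $\gamma\in H^1(T,\cO_T)$ and $\zeta\in H^0(T,K_T)$. Condition (i) holds by the K\"unneth formula. The open set $V$ is the product of $T$ with the affine cone over $C$, on which $\C^*$ acts. Twisting this product by the transition functions of $P_t$ gives a family of fibre bundles over $T$ which extends $M_t^\times$. So (ii) holds too.

\paragraph{The variety $X_2$.}
Let $S$ be a smooth surface with $K_S$ ample and $h^{1,0}(S)=1$, such as a sufficiently ample divisor in the product of $\bP^2$ and an elliptic curve. Let $Y'$ be a projective manifold of dimension $n-3$ with ample canonical bundle and a non-zero canonical form $\sigma$; for $n=3$ it is a point. Put $Y:=S\times Y'$ and let $X_2$ be the projective cone over $(Y,K_Y)$. It is the union of $M$ and the normal affine cone $V=\spec\bigoplus_{k\ge0}H^0(Y,K_Y^k)$, and its only singular point is the vertex.

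Let $\alpha$ be a non-zero holomorphic $1$-form on $S$, and take $\gamma:=\bar\alpha$ and $\zeta:=\alpha\wedge\sigma$. As $K_S$ is ample we have $\int_S c_1(K_S)\wedge\alpha\wedge\bar\alpha\ne0$. This gives (i), again by the K\"unneth formula.

For (ii) we show that $h^0(Y,(K_Y\otimes P_t)^k)$ is constant near $t=0$ for every $k\ge0$. This is clear for $k=0$ and follows from Kodaira vanishing for $k\ge2$. For $k=1$ it suffices to treat $S$. If $P_t$ is non-trivial then $H^2(S,K_S\otimes P_t)=0$, so
\[
h^0(S,K_S\otimes P_t)\ge\chi(K_S)=h^0(S,K_S),
\]
where the equality uses $h^{1,0}(S)=1$. Semicontinuity gives the opposite inequality. By Grauert's theorem the sections of the bundles $(K_Y\otimes P_t)^k$ over $\C[t]/(t^3)$ therefore form a flat graded algebra which reduces to the coordinate ring of $V$. Its spectrum is a deformation of $V$ extending $M_t^\times$. This proves Theorem \ref{main3}. \qed

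\section{Remarks on the Hypotheses}\label{sect: rmk}
\begin{rmk}\label{rmk: compare}
Let $X$ have isolated singularities and write the completed local ring of its Kuranishi space as $\C[[x]]/I$ with $I\subseteq(x)^2$. The obstruction classes of all small extensions form a subspace of the obstruction space $T^2_X$, dual to $I/(x)I$. Concentration upon $X^\sing$ in the sense of Definition \ref{dfn: conc} says that the map $T^2_X\to\bigoplus_{z\in X^\sing}T^2_{X,z}$ is injective on this subspace. In particular $I$ has at most $\sum_z\dim T^2_{X,z}$ generators. The definition in \cite{Im} asks for injectivity only on the classes which arise from the extensions $\C[t]/(t^{k+2})\to\C[t]/(t^{k+1})$. The conifolds of \cite{Im} are Cohen--Macaulay and have $N$ empty, so Theorem \ref{main2} contains \cite[Theorem 1.2]{Im}.
\end{rmk}

\begin{rmk}
The two examples are consistent with Theorem \ref{main1} for different reasons. The obstructed deformation of $X_1$ has volume forms locally but not globally. That of $X_2$ has none near the vertex, where the depth is $2$.
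\end{rmk}

\begin{rmk}
The effectivity of $\De$ cannot be dropped. There are obstructed regular surfaces $X$ with $K_X$ very ample \cite{Vak}. Take a smooth curve $C\in|K_X|$ and put $\De:=-C$. As $H^1(X,K_X)=0$ the curve follows every deformation of $X$, so the pair is obstructed. On a connected non-compact neighbourhood $V$ of $C$, however, every deformation of the pair lifts, because $H^2(V,T_X(-\log C))=0$.
\end{rmk}

\end{document}
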